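\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\hl}{\hat\lambda}
\newcommand{\vn}{\,\overline{\otimes}\,}
\newenvironment{stm}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\sub}[1]{\par\medskip\noindent\textbf{#1.}\ }

\title{Disjointness of non-amenable II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every separable II$_1$ factor $N$ there is a non-amenable separable II$_1$ factor $M$ that is \emph{disjoint} from $N$: the hyperfinite factor $R$ is the only II$_1$ factor that embeds into amplifications of both. We also obtain a continuum of mutually disjoint non-amenable II$_1$ factors. Consequently, no countable list of forbidden subfactors characterizes amenability. For instance, there is a non-amenable II$_1$ factor that does not contain the von Neumann algebra of any non-amenable finitely presented group.
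\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about an arbitrary II$_1$ factor comes from the copies of the hyperfinite factor $R$ that it contains. Murray and von Neumann showed that there always is one [MvN43]. Popa showed in [P18] that in a separable factor it can be placed in coarse position, and also in multiple mixing position, an asymptotic form of being freely complemented. By Connes' theorem [C76], $R$ is the only II$_1$ subfactor of an amenable factor. One would like a non-amenable counterpart of $R$: a factor, or at least a manageable list of factors, one of which can be found inside every non-amenable II$_1$ factor.

We prove in this paper that there is no such list. In fact, two non-amenable factors need not have any non-amenable part in common. We call two II$_1$ factors $M,N$ \emph{disjoint} if every II$_1$ factor that embeds into an amplification of $M$ and into an amplification of $N$ is hyperfinite. The main result is the following.

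\begin{stm}{1.1. Theorem}
For every separable $\mathrm{II}_1$ factor $N$ there is a non-amenable separable $\mathrm{II}_1$ factor $M$ that is disjoint from $N$. Moreover, $M$ can be chosen to embed into $R^\omega$ and to stay at a fixed distance from the non-amenable part of $N$, in the following sense. If $M$ and $N$ are embedded in any tracial von Neumann algebra, and $u_1,\dots,u_n\in N$ are unitaries with
\[
\Big\|\frac1{2n}\sum_{i=1}^n(u_i\otimes\bar u_i+u_i^*\otimes\bar u_i^*)\Big\|_{\min}\le\frac14,
\]
then $\|u_i-E_M(u_i)\|_2>1/200$ for some $i$.
\end{stm}

The norm above is the norm on the coarse bimodule $L^2N\vn L^2N$. Every non-amenable subfactor of $N$ contains unitaries for which it is at most $1/4$ (see 2.1). The factor $M$ is a generic point of a compact space of traces that does not depend on $N$. Two generic points of this space are also disjoint from one another, which gives:

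\begin{stm}{1.2. Theorem}
There is a family of $2^{\aleph_0}$ non-amenable separable $\mathrm{II}_1$ factors, any two of which are disjoint.
\end{stm}

Every countable family of separable factors fits into a single separable factor, so we get:

\begin{stm}{1.3. Corollary}
$1^\circ$ Given any sequence of non-amenable $\mathrm{II}_1$ factors, there is a non-amenable separable $\mathrm{II}_1$ factor that contains none of them.

$2^\circ$ There is a non-amenable separable $\mathrm{II}_1$ factor $M$ with the following property. If $\Gamma$ is a subgroup of a finitely presented group and $L(\Gamma)$ has a trace preserving embedding into $M$, then $\Gamma$ is amenable.
\end{stm}

By Higman's theorem [Hi61], part $2^\circ$ covers all finitely generated recursively presented groups, for instance the free Burnside groups.

The traditional candidate for a smallest non-amenable factor is $L(\F_2)$. Whether it embeds into every non-amenable II$_1$ factor is the W$^*$-version of von Neumann's problem, which for groups was answered negatively by Ol'shanskii [Ol80]. There was evidence for a positive answer. Gaboriau and Lyons proved that $L(\Z\wr\Gamma)$ contains $L(\F_2)$ for every non-amenable $\Gamma$ [GL07], and Bowen, Hoff and Ioana extended their theorem to Bernoulli extensions of equivalence relations [BHI15]. The case $N=L(\F_2)$ of Theorem 1.1 answers the problem negatively. It also shows that the asymptotic freeness in (Theorem 4.7 in [P18]) cannot be improved to freeness, since the resulting factor contains no two diffuse free subalgebras. The point of Theorem 1.1, however, is that $N$ is arbitrary. It may be McDuff, it may contain many commuting non-amenable subfactors, and it may itself be a counterexample to von Neumann's problem.

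Theorem 1.1 also strengthens Ozawa's theorem that no separable II$_1$ factor contains all the others [O04a]. Large families of factors that do not embed into one another have been constructed by rigidity methods (see [NPS07], [PV22]). Those results exclude an embedding of one given factor into another. Disjointness excludes all non-amenable subfactors at once, and we know of no example of it in the literature.

The proof rests on a measure of how far long words are from commuting. Given a finite family $a=(a_s)_s$ of operators, let $a_v$ run over its words of length $k$, and form the matrix of products $a_va_w$. With $v$ as the row index, this matrix is a column times a row. We use its \emph{transpose} $T_k(a)$. If the words nearly commute, the $L^1$-norm of $T_k(a)$ is subexponential in $k$. If conjugation by $a$ has spectral gap on long words, the $L^4$-norm of $T_k(a)$ is exponentially small. Two families with these opposite behaviors at the same scale $k$ cannot be close to each other in any tracial von Neumann algebra (Lemma 2.3.1).

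We then show that a tensor product of free group factors and a matrix algebra can be approximated, in moments, in two ways. In the first, each free group is replaced by a subgroup of a wreath product over a finite expander of large girth, and long words nearly commute. In the second, the commutation between the tensor factors is also twisted by small random phases, and the long words in any non-amenable family are far from commuting. Both approximations retain a fixed non-amenable triple of unitaries. A given non-amenable family in $N$ cannot be close to both, and Baire's theorem finishes the proof.

Several ingredients have known sources. The non-amenability estimate adapts the zig-zag argument of [RVW02], which was applied to iterated wreath products in [RSW06]. It uses the expanders of Bourgain and Gamburd [BG08]. The $L^4$-norm of $T_k$ is a version of Gowers' box norm (cf.\ [GH15]). Random commutation phases were introduced by Speicher [Sp92]. Lemma 5.2.2 is an estimate of Akemann--Ostrand type ([AO75], [O04b]). Our couplings are those that define the free Wasserstein distance [BV01]. The category argument is analogous to those of del Junco for disjointness of transformations [dJ81] and of Champetier for marked groups [Ch00].

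Section 2 contains preliminaries. In Section 3 we construct the space of traces and the two approximations. Sections 4 and 5 contain the $L^1$-estimate and the $L^4$-estimate. The theorems are proved in Section 6, which ends with some open questions.

\section{Some preliminaries}

We refer to [AP17] for the basics of II$_1$ factors. Von Neumann algebras come with a faithful normal tracial state $\tau$, and embeddings are unital and trace preserving. The canonical unitaries of $L(\Gamma)$ are denoted $\lambda_g$. For a finitely supported function $\nu$ on $\Gamma$, or on a group mapping to $\Gamma$, we put $\lambda_\Gamma(\nu)=\sum_g\nu(g)\lambda_g$. For a finite set $Z$, we denote by $\M_Z$ the matrix algebra with matrix units $\ee_{z,z'}$. The symbol $\E$ stands for the uniform average over a finite set.

\sub{2.1. Tuples and their coarse norm}
A \emph{tuple} is a family of operators $a=(a_s)_{s\in S}$, where $S=\{\pm1,\dots,\pm n\}$ and $a_{-s}=a_s^*$. For $v=(s_1,\dots,s_k)\in S^k$ we put $a_v=a_{s_1}\cdots a_{s_k}$. The \emph{coarse norm} of $a$ is
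\[
\rho(a)=\|\E_s\,a_s\otimes\bar a_s\|_{\min}.
\]
We will use the following facts.

(a) If $\xi,\eta$ are unit vectors, then $\E_{v\in S^k}|\langle a_v\xi,\eta\rangle|^2\le\rho(a)^k$. Indeed, the left side is a matrix coefficient of $(\E_s a_s\otimes\bar a_s)^k$.

(b) If $\phi$ is a $^*$-preserving complete contraction, then $\rho(\phi(a))\le\rho(a)$.

(c) In a tracial algebra, $\rho(a)\le\rho_0$ if and only if $\E_{v\in S^{2k}}|\tau(a_v)|^2\le\rho_0^{2k}$ for all $k$. So this is a closed condition on the moments of $a$.

(d) In an amenable tracial algebra, every convex combination of elements $u\otimes\bar u$, with $u$ unitary, has norm $1$. A non-amenable II$_1$ factor contains a tuple of unitaries $u$ with $\rho(u)<1$ ([C76]; see also Lemma 2.2 in [Ha85]). Passing to the words of a large odd length, we may assume $\rho(u)\le1/4$. By Kesten's theorem [K59], the same holds in $L(\Gamma)$ for every non-amenable group $\Gamma$.

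\sub{2.2. Couplings}
Let $a$ be a tuple in $M$ and $u$ a tuple in $N$, with the same index set. We write $a\sim_\eps u$ if $M$ and $N$ embed into a common tracial von Neumann algebra in which $\|a_s-u_s\|_2\le\eps$ for all $s$.

Amalgamated free products show that this relation depends only on the moments of $a$ and the moments of $u$. They also show that couplings $a\sim_\eps u$ and $b\sim_{\eps'}u$ can be realized in a single algebra, with a single copy of $u$. For tuples of contractions, the relation $\sim_\eps$ is closed under convergence of moments, as one sees by taking an ultraproduct.

\sub{2.3. The transposed matrix of products}
For a tuple $a$ in $\cM$ and $k\ge1$, let
\[
T_k(a)=|S|^{-k}\sum_{v,w\in S^k}\ee_{w,v}\otimes a_va_w\ \in\ \M_{S^k}\otimes\cM .
\]
Its $L^p$-norms are taken with respect to $\mathrm{Tr}\otimes\tau$, where $\mathrm{Tr}$ is the unnormalized trace. We also put $\Theta_a(x)=\E_s\,a_s^*xa_s$.

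\begin{stm}{2.3.1. Lemma}
Let $a,b$ be tuples in $\cM$ with the same index set, with $\|b_s\|\le1$ for all $s$.

$1^\circ$ $\|T_k(a)\|_4^4=\E_{v,v'\in S^k}\|\Theta_a^k(a_v^*a_{v'})\|_2^2$.

$2^\circ$ $\big(\E_s\,\tau(a_s^*b_s)\big)^{2k}\le\|T_k(a)\|_4\,\|T_k(b)\|_1^{1/2}$.
\end{stm}

\begin{proof}
The $(v,v')$ entry of $T_k(a)^*T_k(a)$ is $|S|^{-k}\,\E_w\,a_w^*a_v^*a_{v'}a_w=|S|^{-k}\Theta_a^k(a_v^*a_{v'})$. This gives $1^\circ$.

For $2^\circ$, the operator $\Phi(x)=\E_s\,a_s^*xb_s$ is selfadjoint on $L^2\cM$. Jensen's inequality for its spectral measure at the vector $1$, followed by H\"older's inequality, gives
\[
\langle\Phi1,1\rangle^{2k}\le\langle\Phi^{2k}1,1\rangle=\E_{v,w}\,\tau\big((a_va_w)^*b_vb_w\big)
=\langle T_k(b),T_k(a)\rangle\le\|T_k(a)\|_4\|T_k(b)\|_{4/3}.
\]
Finally, $\|T_k(b)\|_{4/3}\le\|T_k(b)\|_1^{1/2}\|T_k(b)\|_2^{1/2}$, and $\|T_k(b)\|_2^2=\E_{v,w}\|b_vb_w\|_2^2\le1$.
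\end{proof}

\sub{2.4. Products of free groups}
Throughout, $\F$ is the free group on $x_1,x_2,x_3$. For a finite set $X$, the length $|g|$ of $g\in\F^X$ is the sum of the lengths of its coordinates. We need two properties of $\Gamma=\F^X$.

(a) The identity of $L(\Gamma)$ is a pointwise $\|\ \|_2$-limit of finitely supported Fourier multipliers that are $^*$-preserving complete contractions ([dCH85]; take tensor products).

(b) There are constants $C_1,C_2$ such that $\|\lambda_\Gamma(f)\|\le C_1(1+\ell)^{C_2}\|f\|_2$ whenever $f$ is supported in the ball of radius $\ell$ ([Ha79], [Jo90]).

\sub{2.5. Expanders of large girth}
Fix elements $h_1,h_2,h_3,t_1,t_2,\dots$ that freely generate a subgroup of $SL_2(\Z)$. We use the same letters for their images in $H=H_p=SL_2(\Z/p\Z)$, where $p$ is a prime. Let $\Pi=\E_{y\in H}\lambda_y$.

By (Theorem 1 in [BG08]), for all large $p$ the Cayley graphs of $H_p$ with respect to $h_1,h_2$ are connected and have a uniform spectral gap. Let $\mu$ be a high convolution power of the lazy simple random walk on $\langle x_1,x_2\rangle\subset\F$, and map this subgroup to $H$ by $x_i\mapsto h_i$. By the result just quoted and by [K59], we may fix the power so that
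\[
\|\lambda_{\F}(\mu)\|\le1/10,\qquad \|\lambda_H(\mu)-\Pi\|\le1/10\quad\text{for all large }p. \tag{2.5.1}
\]
Put $\nu=\mu*\delta_{x_3}*\mu$. Its coefficients are rational, so we can write
\[
\nu*\nu=\frac1m\sum_{i=1}^m\delta_{q_i},\qquad q_i\in\F,
\]
with repetitions allowed.

The matrix entries of a word in $h_1,h_2,h_3,t_1,\dots,t_m$ grow at most exponentially with its length. So there is $\gamma>0$ with the following property. For all large $p$, with $r=r_p=\lfloor\gamma\log p\rfloor$:
\[
\text{no nontrivial reduced word of length}\le2r+4\text{ in }h_1,h_2,h_3,t_1,\dots,t_m\text{ is trivial in }H. \tag{2.5.2}
\]
From now on, all primes are assumed large enough for (2.5.1) and (2.5.2) to hold.

\section{A space of non-amenable traces}

\sub{3.1. A substitution}
Let $\F\wr H=\F^H\rtimes H$, with $(yfy^{-1})(t)=f(y^{-1}t)$. Let $c\in\F^H$ take the value $q_i$ at $t_i$, for $1\le i\le m$, and the value $1$ elsewhere. Its conjugate $c_y=ycy^{-1}$ takes the value $q_i$ at $yt_i$. Define a homomorphism
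\[
\pi_p:\F\to\F\wr H,\qquad x_1\mapsto h_1,\quad x_2\mapsto h_2,\quad x_3\mapsto c\,h_3 .
\]
Write $\pi_p(g)=f_g\,\bar g$, with $f_g\in\F^H$ and $\bar g\in H$, and put $\beta(y,g)=yf_gy^{-1}$ for $y\in H$. Then
\[
\beta(y,gg')=\beta(y,g)\,\beta(y\bar g,g').
\]
We use the same notation coordinatewise. Thus, for $g\in\F^X$ and $y\in H^X$, we have $\bar g\in H^X$ and $\beta(y,g)\in\F^{X\times H}$.

Call a normal subgroup $K\subset\F$ \emph{thin} if $\|\lambda_{\F/K}(\nu)\|\le1/2$. Put $\nu_n=(\check\nu*\nu)^{*n}$, where $\check\nu(g)=\nu(g^{-1})$. Since the trace of $L(\F/K)$ is faithful, $K$ is thin if and only if $\nu_n(K)\le4^{-n}$ for all $n$. The trivial subgroup is thin by (2.5.1).

\begin{stm}{3.1.1. Lemma}
If $K$ is thin, then so is $K'=\pi_p^{-1}(K^H)$.
\end{stm}

\begin{proof}
Let $Q=\F/K$. The group $\F/K'$ embeds into $Q\wr H$, so we may compute the norm in $L(Q\wr H)$. By (2.5.1),
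\[
\|\lambda(\nu)\|\le\|\Pi\lambda_c\lambda_{h_3}\Pi\|+\tfrac15 .
\]
The projection $\Pi$ absorbs $\lambda_y$ for every $y\in H$. Hence $\Pi\lambda_c\lambda_{h_3}\Pi=\Pi\,(\E_y\lambda_{c_y})\,\Pi$. Now write
\[
\E_{y\in H}\,\lambda_{c_y}=\E_{t\in H}\Big(\frac1m\sum_{i=1}^m\lambda_{c_{tt_i^{-1}}}\Big).
\]
Evaluation at $t$ is a homomorphism $Q^H\to Q$, and it sends $c_{tt_i^{-1}}$ to the image of $q_i$. The norm of a positive measure in the regular representation cannot decrease under a homomorphism, because return probabilities cannot decrease. So each inner average has norm at most $\|\lambda_Q(\nu*\nu)\|\le1/4$. Thus $\|\lambda(\nu)\|\le1/4+1/5<1/2$.
\end{proof}

\sub{3.2. Models}
Let $Z,X$ be finite nonempty sets and $d\ge1$. Consider the II$_1$ factor
\[
\cT=\M_Z\otimes\M_d\otimes L(\F^X).
\]
A unitary $W\in\cT$ is \emph{monomial} if
\[
W=\sum_{z\in Z}\ee_{z,\theta(z)}\otimes U_z\otimes\lambda_{g(z)},
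\]
where $\theta$ is a permutation of $Z$, the $U_z\in\M_d$ are unitary, and $g(z)\in\F^X$. Monomial unitaries form a group, and this group generates $\cT$. The data $(\theta,g)$ of a product depend only on the data $(\theta,g)$ of its factors. For a normal subgroup $K\subset\F$, put
\[
\chi_K(W)=|Z|^{-1}\,\big|\{z\in Z\mid\theta(z)=z,\ g(z)\in K^X\}\big| .
\]
Clearly $|\tau(W)|\le\chi_{\{1\}}(W)$.

A \emph{model} is a sequence $W_1,W_2,\dots$ of monomial unitaries in such an algebra $\cT$ that satisfies
\[
\sum_{g\in\F}\nu_n(g)\,\chi_K(W_g)\le4^{-n}\qquad\text{for all }n\text{ and all thin }K. \tag{3.2.1}
\]
Here $W_g$ is the word $g$ evaluated at $W_1,W_2,W_3$. Models exist: take $|Z|=|X|=d=1$ and $W_i=\lambda_{x_i}$ for $i\le3$. Condition (3.2.1) does not involve the unitaries $W_i$ with $i>3$.

\sub{3.3. Two refinements of a model}
Let $\Lambda=\F^X$. The first refinement is the $^*$-homomorphism
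\[
\iota_p:\C\Lambda\to\M_{H^X}\otimes\C[\F^{X\times H}],\qquad
\iota_p(\lambda_g)=\sum_{y\in H^X}\ee_{y,y\bar g}\otimes\lambda_{\beta(y,g)} .
\]

For the second one, let $\cE_p$ be the set of edges of $|X|$ disjoint copies of the Cayley graph of $H$ with respect to $h_1,h_2,h_3$. Edges are oriented from $y$ to $yh_i$. For $y\in H^X$ and $g\in\Lambda$, let $[y;g]\in\Z^{\cE_p}$ be the chain traced by the paths that start at the coordinates of $y$ and follow the coordinates of $g$.

Let $\kappa\ge10$ be an integer and $\zeta=e^{2\pi i/\kappa}$. Let $\omega$ be an antisymmetric matrix indexed by $\cE_p$, with off-diagonal entries $\pm1$. We view it as a bilinear form on $\Z^{\cE_p}$. The twisted regular representation of the finite group $(\Z/\kappa\Z)^{\cE_p}$ provides unitary matrices $V(f)\in\M_{d'}$, for $f\in\Z^{\cE_p}$, with
\[
V(0)=1,\qquad V(f)V(f')=\zeta^{\omega(f,f')}V(f+f').
\]
Define a linear map on $\C\Lambda$ by
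\[
\iota_{p,\omega}(\lambda_g)=\sum_{y\in H^X}\ee_{y,y\bar g}\otimes V([y;g])\otimes\lambda_{\beta(y,g)} .
\]
This map is $^*$-preserving, since $V(f)^*=V(-f)$. It need not be multiplicative. We extend $\iota_p$ and $\iota_{p,\omega}$ by the identity on $\M_Z\otimes\M_d$. Both then send monomial unitaries to monomial unitaries, with $Z,X$ replaced by $Z\times H^X$ and $X\times H$.

\begin{stm}{3.3.1. Lemma}
$1^\circ$ If $(W_i)_i$ is a model, then so are $(\iota_p(W_i))_i$ and $(\iota_{p,\omega}(W_i))_i$.

$2^\circ$ Let $g_1,\dots,g_l\in\Lambda$ have total length $\ell\le r$. If $g_1\cdots g_l\ne1$, then both $\iota_p(\lambda_{g_1})\cdots\iota_p(\lambda_{g_l})$ and $\iota_{p,\omega}(\lambda_{g_1})\cdots\iota_{p,\omega}(\lambda_{g_l})$ have trace $0$. If $g_1\cdots g_l=1$, then the first has trace $1$ and the second has trace
\[
\E_{y\in H^X}\ \zeta^{\sum_{i<j}\omega(f_i,f_j)},\qquad f_i=[y\bar g_1\cdots\bar g_{i-1};g_i].
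\]
\end{stm}

\begin{proof}
$1^\circ$ The two refinements produce the same data $(\theta,g)$, so it suffices to treat $\iota_p$. An element $g\in\F^X$ lies in $(K')^X$ if and only if $\bar g=1$ and $\beta(y,g)\in K^{X\times H}$, and the latter condition does not depend on $y$. Hence $\chi_K(\iota_p(W))=\chi_{K'}(W)$, and we apply Lemma 3.1.1.

$2^\circ$ If $g_1\cdots g_l\ne1$, then its image in $H^X$ is nontrivial by (2.5.2), so the diagonal entries vanish. If $g_1\cdots g_l=1$, the formulas follow from the cocycle identity for $\beta$ and from $\sum_if_i=0$.
\end{proof}

The exponent in $2^\circ$ is at most $\ell^2$ in absolute value. So the joint moments of finitely many elements of $\M_Z\otimes\M_d\otimes\C\Lambda$ are preserved by $\iota_p$, up to any given order, once $p$ is large. They are approximately preserved by $\iota_{p,\omega}$, uniformly in $\omega$, once $p$ and $\kappa$ are large.

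\sub{3.4. The space $\cX$}
A model defines a tracial state on the full group C$^*$-algebra $C^*(\F_\infty)$, by sending the $i$-th generator to $W_i$. We call this state its \emph{law}. Let $\cX$ be the weak$^*$ closure of the set of laws of all models. It is compact and metrizable. For $\tau\in\cX$, let $M_\tau$ be the von Neumann algebra of the GNS representation, and let $a^\tau\in M_\tau$ be the image of $a\in C^*(\F_\infty)$.

\begin{stm}{3.4.1. Proposition}
The space $\cX$ has no isolated points. For every $\tau\in\cX$, the algebra $M_\tau$ is non-amenable and embeds into $R^\omega$. The set of $\tau\in\cX$ for which $M_\tau$ is a $\mathrm{II}_1$ factor is a dense $G_\delta$.
\end{stm}

\begin{proof}
By (3.2.1) with $K=\{1\}$, every $\tau\in\cX$ satisfies $\sum_g\nu_n(g)|\tau(W_g)|^2\le4^{-n}$ for all $n$. Here $W_g$ now denotes a word in the first three generators of $M_\tau$. The left side is the trace of $(Y^*Y)^n$, where $Y=\sum_g\nu(g)W_g\otimes\overline{W_g}$. So $\|Y\|_{\min}\le1/2$, and $M_\tau$ is non-amenable by 2.1(d). The algebras $\cT$ embed into $R^\omega$, and this property passes to limits of laws.

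A basic neighborhood of the law of a model involves only finitely many of the $W_i$. We may replace all later $W_i$, with $i>3$, by arbitrary monomial unitaries. This shows that there are no isolated points. Choosing these unitaries to generate $\cT$ shows that factorial traces are dense in $\cX$. Factorial traces are the extreme points of a metrizable compact convex set, so they form a $G_\delta$. A non-amenable finite factor is of type II$_1$.
\end{proof}

\section{Long words that almost commute}

In this section we show that the first refinement makes $\|T_k\|_1$ small at a suitable scale. The first lemma concerns elements of a direct product that commute in all but a few coordinates.

\begin{stm}{4.1. Lemma}
Let $Y$ be a finite set, $\cF\subset\F^Y$ a finite set, and $n_1,n_2,n_3\ge1$. Assume that:

$(i)$ each $f\in\cF$ has at most $n_1$ nontrivial coordinates;

$(ii)$ all coordinates of all $f\in\cF$ lie in one set $G\subset\F$ with at most $n_2$ elements;

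$(iii)$ for any $f,f'\in\cF$, the elements $f(t)$ and $f'(t)$ commute for all but at most $n_3$ points $t\in Y$.

Then any finite families $(x_v)_v$ and $(y_w)_w$ in the span of $\{\lambda_f\mid f\in\cF\}$ satisfy
\[
\Big\|\sum_{v,w}\ee_{w,v}\otimes x_vy_w\Big\|_1\le(1+2n_1n_2)^{n_3}\Big(\sum_v\|x_v\|_2^2\Big)^{1/2}\Big(\sum_w\|y_w\|_2^2\Big)^{1/2}.
\]
\end{stm}

\begin{proof}
Let $L\subset Y$ and $\alpha:L\to G\setminus\{1\}$. Define a linear map $\Delta_{L,\alpha}$ on $\C[\F^Y]$ as follows. If $f|_L\ne\alpha$, it sends $\lambda_f$ to $0$. If $f|_L=\alpha$, it sends $\lambda_f$ to $\lambda_{f^0}$, where $f^0$ equals $f$ off $L$ and equals $1$ on $L$.

In each coordinate $t$, write
\[
\lambda_{f(t)}\lambda_{f'(t)}=\lambda_{f'(t)}\lambda_{f(t)}+[\lambda_{f(t)},\lambda_{f'(t)}],
\]
and expand the tensor product over $t\in Y$. A commutator vanishes if one of its entries is trivial, and by $(iii)$ at most $n_3$ of the commutators are nonzero. By bilinearity,
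\[
x_vy_w=\sum_{|L|\le n_3}\ \sum_{\alpha,\alpha'}d_{L,\alpha,\alpha'}\,\Delta_{L,\alpha'}(y_w)\,\Delta_{L,\alpha}(x_v),
\qquad d_{L,\alpha,\alpha'}=\bigotimes_{t\in L}[\lambda_{\alpha(t)},\lambda_{\alpha'(t)}].
\]
Note that $\|d_{L,\alpha,\alpha'}\|\le2^{|L|}$.

In this expression $y_w$ stands to the left of $x_v$. So each term gives a matrix, with row index $w$ and column index $v$, that is a column times a row. Its $L^1$-norm is at most $2^{|L|}\xi_{L,\alpha}\eta_{L,\alpha'}$, where
\[
\xi_{L,\alpha}^2=\sum_v\|\Delta_{L,\alpha}(x_v)\|_2^2,\qquad \eta_{L,\alpha'}^2=\sum_w\|\Delta_{L,\alpha'}(y_w)\|_2^2 .
\]
Put $\xi_L^2=\sum_\alpha\xi_{L,\alpha}^2$, and define $\eta_L$ in the same way. There are at most $n_2^{|L|}$ choices of $\alpha$. By the Cauchy--Schwarz inequality, the norm to be estimated is at most
\[
\sum_{|L|\le n_3}(2n_2)^{|L|}\xi_L\eta_L\le\Big(\sum_{|L|\le n_3}(2n_2)^{|L|}\xi_L^2\Big)^{1/2}\Big(\sum_{|L|\le n_3}(2n_2)^{|L|}\eta_L^2\Big)^{1/2}.
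\]
Finally, $\xi_L^2$ is the sum of the squared moduli of the Fourier coefficients of the $x_v$ at those $f$ whose support contains $L$. By $(i)$, each $f$ is counted with total weight at most $\sum_{l\le n_3}(2n_1n_2)^l\le(1+2n_1n_2)^{n_3}$. The same holds for $\eta_L$.
\end{proof}

\begin{stm}{4.2. Lemma}
For every $n\ge1$, the set
\[
\cF=\{\beta(y,g)\mid y\in H^X,\ g\in\F^X,\ |g|\le nr\}\subset\F^{X\times H}
\]
satisfies the hypotheses of Lemma 4.1, with
\[
n_1=|X|mnr,\qquad n_2=(m(2r+1))^n,\qquad n_3=|X|n^2 .
\]
\end{stm}

\begin{proof}
It suffices to treat the case $|X|=1$. Cut $g$ into $n$ words of length at most $r$. By the cocycle identity, $\beta(y,g)$ is a product of $n$ \emph{blocks}. A block is a product $c_{y_1}^{\pm1}\cdots c_{y_l}^{\pm1}$, with $0\le l\le r$, in which each $y_a^{-1}y_b$ is a word of length at most $r$ in $h_1,h_2,h_3$. This gives the bound $n_1$.

Say that a block \emph{touches} $t\in H$ with \emph{label} $i$ if $t=y_at_i$ for some $a$. A block touches a given point with at most one label. Indeed, $y_at_i=y_bt_{i'}$ gives $t_it_{i'}^{-1}=y_a^{-1}y_b$, so $i=i'$ by (2.5.2). Hence the value of a block at any point has the form $q_i^j$ with $|j|\le r$. This gives the bound $n_2$.

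Next, given two blocks, there is at most one point that they touch with different labels. To see this, suppose the first block touches $t$ with label $i$, and the second touches $t$ with label $i'\ne i$. Suppose they touch $t'$ with labels $j$ and $j'$. Then
\[
t^{-1}t'=t_i^{-1}u\,t_j=t_{i'}^{-1}u'\,t_{j'},
\]
where $u,u'$ are words of length at most $r$ in $h_1,h_2,h_3$. By (2.5.2), the second equality holds in the free group. There, $t_i^{-1}ut_j$ is either trivial or has a reduced form that begins with $t_i^{-1}$, and similarly for the other side. Since $i\ne i'$, both sides are trivial. So $t=t'$.

Now let $f,f'\in\cF$. There are at most $n^2$ points that a block of $f$ and a block of $f'$ touch with different labels. Consider any other point $t$ with $f(t)\ne1$ and $f'(t)\ne1$. All blocks of $f$ and of $f'$ that touch $t$ do so with the same label $i$. Hence $f(t)$ and $f'(t)$ are both powers of $q_i$, and they commute.
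\end{proof}

\begin{stm}{4.3. Proposition}
Let $b$ be a tuple in $\M_D\otimes\C[\F^X]$ such that $\iota_p(b)$ consists of contractions for every $p$. Then there are pairs $(p,k)$, with both entries arbitrarily large, such that
\[
\|T_k(\iota_p(b))\|_1\le(5/4)^k .
\]
\end{stm}

\begin{proof}
Choose $\ell\ge1$ such that every $b_s$ is supported in the ball of radius $\ell$. Fix $n$, and put $k=\lfloor nr/\ell\rfloor$ and $D'=D|H|^{|X|}$. For $v\in S^k$, write $\iota_p(b_v)=\sum_{i,j}\ee_{i,j}\otimes b_v^{ij}$, as a matrix of size $D'$. Its entries are supported in the set $\cF$ of Lemma 4.2.

Let $\xi_{ij}^2=\E_v\|b_v^{ij}\|_2^2$. Since $\iota_p(b_v)$ is a contraction, $\sum_{i,j}\xi_{ij}^2\le D'$. Each matrix unit has $L^1$-norm $1/D'$. So Lemma 4.1 gives
\[
\|T_k(\iota_p(b))\|_1\le\frac{(1+2n_1n_2)^{n_3}}{D'}\sum_{i,j,l}\xi_{ij}\xi_{jl}\le D'(1+2n_1n_2)^{n_3}.
\]
Here we used $\sum_{i,j,l}\xi_{ij}\xi_{jl}\le D'\sum_{i,j}\xi_{ij}^2$.

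Let $p\to\infty$ with $n$ fixed. Then $n_3\log(1+2n_1n_2)=O(\log r)$, while $\log D'\le\log D+3|X|\log p$ and $r\sim\gamma\log p$. Therefore
\[
\limsup_{p\to\infty}\frac1k\log\|T_k(\iota_p(b))\|_1\le\frac{3|X|\ell}{\gamma n}.
\]
It remains to choose $n$ large.
\end{proof}

\section{Long words that do not commute}

We now show that the second refinement makes $\|T_k\|_4$ exponentially small. The rate has to be independent of the number $|X|$ of tensor factors. The obstacle is that a word supported in some of the factors commutes with any word supported in the others. The random phases remove this obstacle, however small they are. We first work in the limit $p\to\infty$.

\sub{5.1. The limit algebra}
Let $\Lambda=\F^X$. Let $\cE$ be the set of edges of $|X|$ disjoint copies of the Cayley tree of $\F$, oriented from $y$ to $yx_i$. The group $\Lambda$ acts on $\cE$ by left translation.

For $y,z\in\Lambda$, let $[y,z]$ be the chain on $\cE$ traced by the geodesics from the coordinates of $y$ to those of $z$. Then $[y,z]+[z,z']=[y,z']$. The coefficients of $[y,z]$ are $0$ or $\pm1$, so we also view $[y,z]$ as a set of $|y^{-1}z|$ oriented edges.

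Let $\Omega$ be the space of antisymmetric matrices $\omega$ on $\cE$ with off-diagonal entries $\pm1$. We give it the measure for which the entries at distinct unordered pairs are independent and uniform. Let $\Lambda$ act on $A=\M_D\otimes L^\infty(\Omega)$, trivially on $\M_D$, by $\alpha_g(\omega(e,e'))=\omega(ge,ge')$. With $\zeta=e^{2\pi i/\kappa}$ as before, put
\[
\sigma(g,h)=\zeta^{\omega([1,g],[g,gh])}\in L^\infty(\Omega).
\]
This is a $2$-cocycle, because $\omega$ is bilinear. Let $\cB$ be the twisted crossed product of $A$ by $\Lambda$, with its usual trace. Its canonical unitaries satisfy $\hl_g\hl_h=\sigma(g,h)\hl_{gh}$ and $\hl_g^*=\hl_{g^{-1}}$. By induction,
\[
\hl_{g_1}\cdots\hl_{g_l}=\zeta^{\sum_{i<j}\omega(f_i,f_j)}\,\hl_{g_1\cdots g_l},\qquad f_i=[g_1\cdots g_{i-1},\,g_1\cdots g_i]. \tag{5.1.1}
\]
For $x=\sum_gx(g)\otimes\lambda_g\in\M_D\otimes\C\Lambda$, put $\hat x=\sum_gx(g)\hl_g\in\cB$.

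The formula $\hl_y\,x=\sum_zx(y,z)\hl_z$ represents each $x\in\cB$ faithfully as a matrix over $A$, indexed by $\Lambda$. In particular,
\[
\hat x(y,z)=x(y^{-1}z)\,\zeta^{\omega([1,y],[y,z])}. \tag{5.1.2}
\]
Let $x$ belong to the $^*$-algebra generated by elements of this form. Evaluating its matrix at $\omega\in\Omega$ gives an operator $x^\omega$ on $\C^D\otimes\ell^2\Lambda$. The map $x\mapsto x^\omega$ is a $^*$-homomorphism, and $\|x\|\le\sup_\omega\|x^\omega\|$.

\sub{5.2. Spectral gap on long words}
For the rest of this section, $a$ is a tuple in $\M_D\otimes\C\Lambda\subset\M_D\otimes L(\Lambda)$ with
\[
\max_s\|a_s\|<1,\qquad \rho(a)<1/4 .
\]

\begin{stm}{5.2.1. Lemma}
If $\kappa$ is large enough, then $\|\hat a_s^\omega\|\le1$ and $\rho(\hat a^\omega)\le1/4$, for all $s$ and all $\omega\in\Omega$.
\end{stm}

\begin{proof}
Let $Y$ be either $a_s$ or $\E_s\,a_s\otimes\bar a_s$. We view it as an element of $\M_{D''}\otimes\C\Gamma$, with $\Gamma=\Lambda$ or $\Gamma=\Lambda\times\Lambda$. Let $Y^\omega$ be the corresponding operator built from $\hat a^\omega$. It suffices to show that $\limsup_{\kappa\to\infty}\sup_\omega\|Y^\omega\|\le\|Y\|$.

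Fix $n$. The exponents in (5.1.1) are bounded in terms of the lengths of the $g_i$. So the $(y,yg)$ entry of $(Y^{\omega*}Y^\omega)^n$ is a unimodular multiple of the Fourier coefficient $(Y^*Y)^n(g)$, up to an error that tends to $0$ as $\kappa\to\infty$, uniformly in $y$ and $\omega$. The entry vanishes unless $|g|\le Cn$, where $C$ depends only on $a$.

Dominate this matrix, entry by entry, by a convolution operator with nonnegative coefficients, and apply 2.4(b). We get
\[
\limsup_{\kappa\to\infty}\ \sup_\omega\|Y^\omega\|^{2n}\le C_1(1+Cn)^{C_2}\sqrt{D''}\,\|(Y^*Y)^n\|_2\le C_1(1+Cn)^{C_2}\sqrt{D''}\,\|Y\|^{2n}.
\]
Now take $2n$-th roots and let $n\to\infty$.
\end{proof}

Fix $\kappa\ge10$ as in Lemma 5.2.1, and write $\Theta=\Theta_{\hat a}$. This is a selfadjoint contraction on $L^2\cB=\bigoplus_gL^2(A)\hl_g$. Let $Q_\ell$ be the orthogonal projection onto the sum of the summands with $|g|>\ell$.

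\begin{stm}{5.2.2. Lemma}
We have $\limsup_{\ell\to\infty}\|Q_\ell\Theta Q_\ell\|\le1/4$.
\end{stm}

\begin{proof}
The idea is to mark a few edges of a long word $g$. Conjugation then picks up an independent random phase from each pair that consists of a marked edge and an edge of the conjugating element.

\smallskip
\emph{Step 1: marked words.} Put $\delta=\cos(4\pi/\kappa)\in(0,1)$, and fix $j$ with $6|X|\delta^j<1$. Let $\mathcal L$ be the set of all $j$-element sets of oriented edges. Let $\pi$ be the permutation representation of $\Lambda$ on $\ell^2\mathcal L$, and let $(\xi_L)_L$ be the standard basis. Write $\Theta$ as the finite sum of the operators
\[
\Theta_{h,h'}(x)=\E_s\,(a_s(h)\hl_h)^*\,x\,(a_s(h')\hl_{h'}),\qquad h,h'\in\Lambda .
\]
The operator $\Theta_{h,h'}$ maps $L^2(A)\hl_g$ into $L^2(A)\hl_{h^{-1}gh'}$, and its adjoint is $\Theta_{h^{-1},h'^{-1}}$. So
\[
\widetilde\Theta=\sum_{h,h'}\Theta_{h,h'}\otimes\pi(h^{-1})
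\]
is a bounded selfadjoint operator on $L^2\cB\otimes\ell^2\mathcal L$. Let $\cH$ be the sum of the subspaces $L^2(A)\hl_g\otimes\xi_L$ with $L\subset[1,g]$. Let $\Theta_0$ be the compression of $\widetilde\Theta$ to $\cH$.

For $|g|\ge j$, let $\psi_g\in\ell^2\mathcal L$ be the normalized indicator function of $\{L\mid L\subset[1,g]\}$. For $\ell\ge j$, the formula $J(\phi\hl_g)=\phi\hl_g\otimes\psi_g$ defines an isometry $J:Q_\ell L^2\cB\to\cH$. The operator $J^*\Theta_0J$ is obtained from $Q_\ell\Theta Q_\ell$ by multiplying the restriction of $\Theta_{h,h'}$ to $L^2(A)\hl_g$ by the scalar
\[
\langle\psi_g,\pi(h)\psi_{h^{-1}gh'}\rangle .
\]
The chains $[1,g]$ and $[h,gh']$ differ on at most $|h|+|h'|$ edges. So this scalar tends to $1$ as $|g|\to\infty$. Hence $\|J^*\Theta_0J-Q_\ell\Theta Q_\ell\|\to0$ as $\ell\to\infty$, and it suffices to prove that $\|\Theta_0\|\le1/4$.

Consider the vectors $\eta=\phi\hl_g\otimes\xi_L$, where $L\subset[1,g]$ and $\phi\in A$ depends on finitely many entries of $\omega$. They span a dense subspace of $\cH$. By the spectral theorem, it is enough to show that each of them satisfies
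\[
|\langle\Theta_0^n\eta,\eta\rangle|\le C_\eta\,4^{-n}\qquad\text{for all }n. \tag{5.2.3}
\]

\smallskip
\emph{Step 2: a formula for the moments.} Fix such a vector $\eta$. Each oriented edge cuts its tree into a part behind it and a part ahead of it. Let $\Lambda_-$ be the set of $y\in\Lambda$ that lie behind every edge of $L$, and let $\Lambda_+$ be the set of those that lie ahead of every edge of $L$. Then $L\subset[y,z]$ if and only if $y\in\Lambda_-$ and $z\in\Lambda_+$. In particular, $1\in\Lambda_-$ and $g\in\Lambda_+$. A chain $[y,y']$ vanishes on the edges of $L$ whenever $y,y'$ both lie in $\Lambda_-$ or both lie in $\Lambda_+$.

Let $P_\pm$ be the projections onto $\ell^2\Lambda_\pm$. For $w=(s_1,\dots,s_n)$, define matrices over $A$ by
\[
B_w^\pm=(P_\pm\hat a_{s_1}P_\pm)\cdots(P_\pm\hat a_{s_n}P_\pm).
\]
A vector $\hl_h^*\,\psi\,\hl_z\otimes\xi_{h^{-1}L}$, with $\psi\in A$, lies in $\cH$ if $h\in\Lambda_-$ and $z\in\Lambda_+$. Otherwise it is orthogonal to $\cH$. By induction on $n$,
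\[
\Theta_0^n\eta=\E_{w\in S^n}\sum_{h\in\Lambda_-,\,z\in\Lambda_+}\hl_h^*\,B_w^-(1,h)^*\,\phi\,B_w^+(g,z)\,\hl_z\otimes\xi_{h^{-1}L}.
\]
Only the terms with $hL=L$ and $z=hg$ contribute to the inner product with $\eta$. Since $\hl_{hg}=\overline{\sigma(h,g)}\,\hl_h\hl_g$, we obtain
\[
\langle\Theta_0^n\eta,\eta\rangle=\sum_{h}\ \E_w\,\tau\Big(B_w^-(1,h)^*\,\phi\,B_w^+(g,hg)\,\overline{\sigma(h,g)}\,\alpha_h(\phi)^*\Big). \tag{5.2.4}
\]
The sum is over those $h\in\Lambda_-$ with $hL=L$ and $hg\in\Lambda_+$.

\smallskip
\emph{Step 3: averaging the phases.} Call an entry $\omega(e,e')$ \emph{marked} if $e$ or $e'$ is an edge of $L$. Let $\mathbf 1_L$ be the chain defined by $L$. We read off from (5.1.2) how the factors in (5.2.4) depend on the marked entries.

\begin{itemize}
\item The factor $B_w^-(1,h)$ does not depend on them, since all chains involved vanish on $L$.
\item For $y\in\Lambda_+$, the chain $[1,y]$ equals $\mathbf 1_L$ plus a chain that vanishes on $L$. Summing along a path in $\Lambda_+$, we see that $B_w^+(g,hg)$ is $\zeta^{\omega(\mathbf 1_L,[g,hg])}$ times a function of the unmarked entries.
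\item For the same reason, $\overline{\sigma(h,g)}=\zeta^{-\omega([1,h],[h,hg])}$ is $\zeta^{\omega(\mathbf 1_L,[1,h])}$ times a function of the unmarked entries.
\end{itemize}

So, apart from $\phi$ and $\alpha_h(\phi)$, the marked entries enter only through the scalar
\[
\zeta^{\omega(\mathbf 1_L,\ [1,h]+[g,hg])}.
\]
We have $[g,hg]=[1,h]+h[1,g]-[1,g]$. Hence the chain $[1,h]+[g,hg]$, which vanishes on $L$, has coefficient $\pm2$ on at least $|h|-2|g|$ edges. Suppose that $\phi$ depends on $n_\phi$ entries. Then at least $j(|h|-2|g|)-2n_\phi$ independent entries of $\omega$ appear in the $h$-th term of (5.2.4) only through a factor $\zeta^{\pm2\omega(e,e')}$. Each such factor has mean $\delta$. Integrating these entries first, we bound the $h$-th term by
\[
\delta^{\,j(|h|-2|g|)-2n_\phi}\,\|\phi\|^2\ \sup_\omega\ \E_w\,\|B_w^-(1,h)(\omega)\|\,\|B_w^+(g,hg)(\omega)\| .
\]

By Lemma 5.2.1 and 2.1(b), the tuples $P_\pm\hat a^\omega P_\pm$ have coarse norm at most $1/4$. By 2.1(a) and the Cauchy--Schwarz inequality, the supremum above is at most $D^24^{-n}$. There are at most $(6|X|)^l$ elements $h$ of length $l$, so $\sum_h\delta^{j|h|}<\infty$. This proves (5.2.3).
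\end{proof}

\begin{stm}{5.3. Proposition}
Let $a$ be as in 5.2, and let $\kappa$ be large enough. Then there is a constant $C$ with the following property. For every $k$, and every prime $p$ that is large enough in terms of $k$, some antisymmetric sign matrix $\omega$ on $\cE_p$ satisfies
\[
\|T_k(\iota_{p,\omega}(a))\|_4\le C\,k^{1/2}\,2^{-k/2}.
\]
\end{stm}

\begin{proof}
We first prove this bound for $T_k(\hat a)$. By Lemma 5.2.2, fix $\ell$ such that $Q=Q_\ell$ satisfies $\|Q\Theta Q\|\le1/2$. For a unit vector or a shorter vector $\xi\in L^2\cB$, and $i\ge1$,
\[
\|Q\Theta^i\xi\|_2\le\tfrac12\|Q\Theta^{i-1}\xi\|_2+\|(1-Q)\Theta^{i-1}\xi\|_2 .
\]
Therefore
\[
\|\Theta^k\xi\|_2\le2^{-k}+\sum_{i=0}^k\|(1-Q)\Theta^i\xi\|_2 . \tag{5.3.1}
\]

Take $\xi=\hat a_v^*\hat a_{v'}$, with $v,v'\in S^k$. Then $\Theta^i\xi$ is an average of elements $x\hat a_{v'}x'$, where $x,x'$ are words in $\hat a$ that do not depend on $v'$. The operators $x^\omega,x'^\omega$ are contractions, and
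\[
\|(1-Q)(x\hat a_{v'}x')\|_2^2=\int_\Omega\ \sum_{|g|\le\ell}\big\|(x^\omega\hat a^\omega_{v'}x'^\omega)(1,g)\big\|_2^2\ d\omega .
\]
By 2.1(a), the average of this quantity over $v'$ is at most $C'4^{-k}$, where $C'=D\,|\{g\in\Lambda:|g|\le\ell\}|$. By convexity, $\E_{v'}\|(1-Q)\Theta^i\xi\|_2^2\le C'4^{-k}$ as well. Now Lemma 2.3.1.$1^\circ$, (5.3.1) and Minkowski's inequality give
\[
\|T_k(\hat a)\|_4^2\le\big(1+(k+1)\sqrt{C'}\big)\,2^{-k}.
\]

It remains to pass to a finite $p$. The number $\|T_k(\cdot)\|_4^4$ is a linear combination of moments of order $8k$. Choose $p$ so large that every product of $8k$ elements from the supports of the $a_s$ has total length at most $r$. By (2.5.2), each ball of radius $r$ in a Cayley tree of $\F$ maps injectively into the Cayley graph of $H$. Comparing Lemma 3.3.1.$2^\circ$ with (5.1.1), we find that the average over all antisymmetric sign matrices $\omega$ on $\cE_p$ satisfies
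\[
\E_\omega\|T_k(\iota_{p,\omega}(a))\|_4^4=\|T_k(\hat a)\|_4^4 .
\]
Some $\omega$ does at least as well as the average.
\end{proof}

\section{Disjoint factors}

We can now prove the main results. By a \emph{polynomial tuple} we mean a tuple in $\C\F_\infty$ whose entries are contractions in $C^*(\F_\infty)$. Those with coefficients in $\mathbb Q(i)$ form a countable set. By Kaplansky's theorem, for every $\tau\in\cX$ their images are $\|\ \|_2$-dense among the tuples of contractions in $M_\tau$.

\begin{stm}{6.1. Lemma}
Let $u$ be a tuple of unitaries in some tracial von Neumann algebra, with $\rho(u)\le1/4$. Let $b$ be a polynomial tuple with the same index set. Then the set
\[
\{\tau\in\cX\mid b^\tau\sim_{1/100}u\}
\]
is closed and has empty interior.
\end{stm}

\begin{proof}
The set is closed by 2.2. Put $\eps=1/100$, and suppose that the set contains a nonempty open set $\mathcal V$. Choose a model $(W_i)_i$ in $\cT=\M_D\otimes L(\Lambda)$ whose law lies in $\mathcal V$. Here $D=d|Z|$ and $\Lambda=\F^X$. Let $b^0$ be the tuple $b$ evaluated at $(W_i)_i$. Its entries lie in $\M_D\otimes\C\Lambda$.

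We first replace $b^0$ by a nearby tuple of small coarse norm. Realize the coupling $b^0\sim_\eps u$ in an algebra that contains $\cT$. Then $\|E_\cT(u_s)-b^0_s\|_2\le\eps$. Apply to $E_\cT(u)$ a multiplier from 2.4(a), and multiply the result by a scalar slightly less than $1$. By 2.1(b), we obtain a tuple $a$ in $\M_D\otimes\C\Lambda$ with
\[
\max_s\|a_s\|<1,\qquad\rho(a)<1/4,\qquad\max_s\|a_s-b_s^0\|_2<2\eps .
\]

Fix $\kappa$ so large that Proposition 5.3 applies to $a$, and that the following holds for all large $p$ and all $\omega$. The law $\tau_{p,\omega}$ of the model $(\iota_{p,\omega}(W_i))_i$ lies in $\mathcal V$, and $\|\iota_{p,\omega}(a_s)-b_s^{\tau_{p,\omega}}\|_2<2\eps$ for all $s$. This is possible by Lemma 3.3.1. It follows that
\[
\iota_{p,\omega}(a)\sim_{3\eps}u .
\]

For all large primes $p'$, the law of the model $(\iota_{p'}(W_i))_i$ also lies in $\mathcal V$. The tuple $b$, evaluated at this model, is $\iota_{p'}(b^0)$. So $\iota_{p'}(b^0)$ consists of contractions, and
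\[
\iota_{p'}(b^0)\sim_\eps u .
\]

By Proposition 4.3, we can choose $p'$ and $k$, both arbitrarily large, such that $y=\iota_{p'}(b^0)$ satisfies $\|T_k(y)\|_1\le(5/4)^k$. By Proposition 5.3, we can then choose $p$ and $\omega$ such that $x=\iota_{p,\omega}(a)$ satisfies $\|T_k(x)\|_4\le Ck^{1/2}2^{-k/2}$. The constant $C$ does not depend on $k$.

Realize the two couplings in one algebra. There,
\[
|\tau(x_s^*y_s)-1|\le\|x_s-u_s\|_2+\|y_s-u_s\|_2\le4\eps .
\]
So Lemma 2.3.1.$2^\circ$ gives
\[
(0.96)^{2k}\le C\,k^{1/2}\,(5/8)^{k/2}.
\]
Since $(0.96)^2>0.92$ and $(5/8)^{1/2}<0.8$, this is false for large $k$.
\end{proof}

\begin{stm}{6.2. Theorem}
Let $N$ be a separable $\mathrm{II}_1$ factor. For all $\tau$ in a dense $G_\delta$ subset of $\cX$, the algebra $M_\tau$ is a non-amenable $\mathrm{II}_1$ factor with the following property. There is no tuple of contractions $x$ in $M_\tau$ and no tuple of unitaries $u$ in $N\vn R$ such that $\rho(u)\le1/4$ and $x\sim_{1/200}u$. In particular, $M_\tau$ is disjoint from $N$.
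\end{stm}

\begin{proof}
For each index set $S$, choose a countable $\|\ \|_2$-dense subset of the set of tuples of unitaries in $N\vn R$ with coarse norm at most $1/4$. Apply Lemma 6.1 to each of these tuples and each rational polynomial tuple. By Baire's theorem and Proposition 3.4.1, there is a dense $G_\delta$ set of traces $\tau$ that avoid all the resulting nowhere dense sets, and for which $M_\tau$ is a non-amenable II$_1$ factor.

Suppose that for such a $\tau$ we had $x\sim_{1/200}u$ as in the statement. Approximating $x$ and $u$, we would get $b^\tau\sim_{1/100}u'$ for one of the countably many pairs $(b,u')$. This is excluded.

Finally, suppose that a non-amenable II$_1$ factor $P$ embeds into $M_\tau^t$ and into $N^{t'}$. Then $P^{1/t}$ embeds into $M_\tau$. It also embeds into $N^{t'/t}\subset N^{t'/t}\vn R^{t/t'}\simeq N\vn R$. By 2.1(d), it contains a tuple of unitaries with coarse norm at most $1/4$. The images $x$ and $u$ of this tuple satisfy $x\sim_0u$, a contradiction. So every II$_1$ factor that embeds into both amplifications is amenable, and hence hyperfinite by [C76].
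\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Take $M=M_\tau$ as in Theorem 6.2. It embeds into $R^\omega$ by Proposition 3.4.1. The estimate on distances follows by taking $x=E_M(u)$.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Let $b$ be a rational polynomial tuple. Let $b'$ be a tuple with rational coefficients in some $\M_{2^n}\otimes\C\F_\infty$, whose entries are contractions in $\M_{2^n}\otimes C^*(\F_\infty)$. For each $\tau'$, the images of such tuples $b'$ are dense among the tuples of contractions in $R\vn M_{\tau'}$.

Let $F_{b,b'}$ be the set of pairs $(\tau,\tau')\in\cX\times\cX$ for which some tuple of unitaries $u$ satisfies
\[
\rho(u)\le1/4,\qquad b^\tau\sim_{1/300}u,\qquad (b')^{\tau'}\sim_{1/300}u .
\]
This set is closed, by 2.1(c), 2.2 and the compactness of the space of laws of $u$.

Suppose that $F_{b,b'}$ contains a nonempty open set $\mathcal V\times\mathcal V'$. Fix $(\tau_0,\tau')$ in this set, together with a corresponding tuple $u$. For every $\tau\in\mathcal V$ we have $b^\tau\sim_{2/300}(b')^{\tau'}$, and hence $b^\tau\sim_{1/100}u$. This contradicts Lemma 6.1. So $F_{b,b'}$ is nowhere dense.

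Consider the pairs of factorial traces that lie outside all of the countably many sets $F_{b,b'}$. They form a comeager subset of $\cX\times\cX$. For each such pair, $M_\tau$ and $M_{\tau'}$ are disjoint, by the last paragraph of the proof of Theorem 6.2. Since $\cX$ has no isolated points, Mycielski's theorem (Theorem 19.1 in [Ke95]) gives a Cantor subset of $\cX$ all of whose pairs of distinct points lie in this comeager set.
\end{proof}

\begin{proof}[Proof of Corollary 1.3]
$1^\circ$ A non-separable factor does not embed into a separable one, so we may assume that the given factors are separable. Apply Theorem 1.1 to their tensor product.

$2^\circ$ Let $N=L(G)$, where $G$ is the free product of all finitely presented groups, one from each isomorphism class. Let $M$ be given by Theorem 1.1. Suppose that $\Gamma\subset G$ is non-amenable and that $L(\Gamma)$ embeds into $M$. Then $M*_{L(\Gamma)}N$ contains both $M$ and $N$. By 2.1(d), their common subalgebra $L(\Gamma)$ contains a tuple of unitaries with coarse norm at most $1/4$. This contradicts the second part of Theorem 1.1.
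\end{proof}

\sub{6.3. Remarks}
$1^\circ$ Our factors come from a category argument, and the phases in 3.3 take us outside the class of group factors. We do not know whether the factor $M$ in Theorem 1.1 can be chosen to be a group factor, to be full, or to have property (T).

$2^\circ$ Corollary 1.3 excludes any prescribed countable family of non-amenable groups. We do not know whether some non-amenable II$_1$ factor contains no non-amenable group factor at all.

$3^\circ$ Theorem 1.1 says that $M$ stays away from the non-amenable part of $N$, in whatever way the two factors are placed in a larger algebra. In the spirit of the coarse pairs of [P18], one can ask for more. Are there non-amenable II$_1$ factors $M,N$ such that every Hilbert $M$--$N$ bimodule is weakly contained in the coarse bimodule? The estimates in this paper do not decide this.

\end{document}
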